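\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ui}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sD}{\mathsf D}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\dG}{\mathrm d\Gamma}
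\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Optimal rate in the quintic Gross--Pitaevskii limit]{The 3D quintic Gross--Pitaevskii limit without an energy condition: optimal rate, uniformly in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons in $\R^3$ with a bounded, nonnegative three-body interaction in the Gross--Pitaevskii regime. We prove that a factorised initial state remains condensed in the solution of the quintic Gross--Pitaevskii equation, and that the supremum of its depletion over all times is of order exactly $1/N$. The upper bound extends to all initial states with few excitations. No assumption is made on their energy or on their correlations.
\end{abstract}

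\maketitle
\tableofcontents

\section{Introduction and main result}

This paper concerns the rate at which the dynamics of a Bose gas with three-body interactions approaches the quintic Gross--Pitaevskii (GP) equation. We show that if a condensate starts with a bounded number of excited particles, then their expected number stays bounded for all times, whatever the energy of the state.

In the mean-field regime, the coherent state method of Hepp \cite{Hepp} was made quantitative by Rodnianski and Schlein \cite{RS}, and the rate $1/N$ for factorised data with Coulomb interaction was obtained in \cite{CLS}. For two-body interactions in the GP regime, Erd\H os, Schlein and Yau \cite{ESY} proved convergence without a rate for a class of data that contains the factorised states. The formation of correlations in such states was studied in \cite{EMS}. Rates were obtained in \cite{BOS,BK,BS,Pickl}, a norm approximation in \cite{COS}, and bounds uniform in time in \cite{ChLS}. These quantitative results need initial data that already carry the right short-range correlations. Benedikter, de Oliveira and Schlein \cite{BOS} asked whether any rate holds for uncorrelated data. We answer the three-body version of this question.

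\subsection{The model}

On the symmetric subspace of $L^2(\R^{3N})$, let
\[
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j<k}NV\big(N^{1/2}(x_i-x_j,x_i-x_k)\big),\qquad \Psi_{N,t}=e^{-\ui tH_N}\Psi_{N,0}.
\]
We identify a function of $(x-y,x-z)$ with a translation invariant function of $(x,y,z)$. Let $\omega$ be the solution of
\[
(-\Delta_x-\Delta_y-\Delta_z)\omega=V(1-\omega)
\]
that vanishes at infinity in $\R^6$, and let $b=\int_{\R^6}V(1-\omega)$ be the scattering hypervolume; see \cite{NRT}. The GP equation and its energy are
\begin{equation}\label{eq:GP}
\ui\partial_t\varphi_t=-\Delta\varphi_t+\frac b2|\varphi_t|^4\varphi_t,\qquad \cE^{\rm GP}[\varphi]=\int|\nabla\varphi|^2+\frac b6\int|\varphi|^6.
\end{equation}
If $\gamma^{(1)}_{N,t}$ is the one-particle density matrix of $\Psi_{N,t}$, the number of excitations and the depletion are
\[
\cN_+(t)=\sum_{i=1}^N\big(1-|\varphi_t\rangle\langle\varphi_t|\big)_i,\qquad
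\delta_N(t)=1-\langle\varphi_t,\gamma^{(1)}_{N,t}\varphi_t\rangle=\frac1N\langle\Psi_{N,t},\cN_+(t)\Psi_{N,t}\rangle .
\]

Quintic equations were derived from less singular interactions in \cite{CP,CH,NS}. The closest work to ours is that of Triay and Visconti \cite{TV}, who treated $H_N$ and proved for $\varphi_0\in H^6$ that
\begin{equation}\label{eq:TV}
\delta_N(t)\le Ce^{c|t|}\Big(\mathrm{Tr}\big|\gamma^{(1)}_{N,0}-|\varphi_0\rangle\langle\varphi_0|\big|+\big|N^{-1}\langle\Psi_{N,0},H_N\Psi_{N,0}\rangle-\cE^{\rm GP}[\varphi_0]\big|+N^{-1/2}\Big).
\end{equation}
For $\Psi_{N,0}=\varphi_0^{\otimes N}$ the energy term tends to $\frac16\|\varphi_0\|_6^6\int V\omega$, so \eqref{eq:TV} does not give convergence.

\subsection{Main result}

\begin{assumption}\label{ass}
The function $V:\R^6\to[0,\infty)$ is bounded and compactly supported, and $V(x-y,x-z)$ is symmetric in $x,y,z$.
\end{assumption}

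We call $V$ \emph{monotone} if, in addition, it is a smooth function of $|x-y|^2,|y-z|^2,|z-x|^2$ that is nonincreasing in each of these variables.

\begin{theorem}\label{th:main}
Let $V$ satisfy Assumption~\ref{ass} and let $\varphi_0\in H^6(\R^3)$ be normalised. There are a constant $C$ and a sequence $n_N\to\infty$, depending only on $V$ and $\varphi_0$, such that for every $N$ and every normalised symmetric $\Psi_{N,0}$,
\begin{equation}\label{eq:main}
\sup_{t\in\R}\delta_N(t)\le C\Big(\delta_N(0)+\frac1N\Big)+2\big\|\1(\cN_+(0)>n_N)\Psi_{N,0}\big\|^2 .
\end{equation}
If $V$ is monotone, one can take $n_N=N^\theta$ for some $\theta>0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $V\neq0$ satisfy Assumption~\ref{ass}, let $\varphi_0\in H^6(\R^3)$ be normalised and let $\Psi_{N,0}=\varphi_0^{\otimes N}$. There are $c,C>0$ such that, for large $N$,
\[
\frac cN\le\sup_{t\in\R}\delta_N(t)\le\frac CN .
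\]
\end{corollary}

Three comments are in order.
\begin{enumerate}
\item Compared with \eqref{eq:TV}, the energy term and the factor $e^{c|t|}$ are absent from \eqref{eq:main}, and $N^{-1/2}$ is replaced by $N^{-1}$. The state may have infinite energy. We also do not need the positive core of $V$ assumed in \cite{TV}.
\item If $V$ is monotone and the moment of $\cN_+(0)$ of order $\lceil1/\theta\rceil$ is bounded, Markov's inequality gives $\sup_t\delta_N(t)\le C/N$. Hence the correction of order $N^{1/2}$ to the energy \cite{Brooks} does not limit the rate. For general $V$, the bound $\delta_N(0)=O(1/N)$ alone implies $\sup_t\delta_N(t)\to0$.
\item Theorem~\ref{th:main} does not contain \eqref{eq:TV}. That bound remains the better one for data with many excitations and nearly the GP energy, and it allows some unbounded potentials. One would like to drop the last term of \eqref{eq:main} for all states of bounded energy per particle. We do not prove this.
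\end{enumerate}

\medskip
\noindent{\bf Organisation of the paper.} Section~\ref{sec:2} deduces Theorem~\ref{th:main} and Corollary~\ref{cor} from two propositions. One of them, a norm approximation of the fluctuation dynamics, is proved in Section~\ref{sec:3}. The other is a smoothing estimate for a fixed number of particles, proved in Section~\ref{sec:4}. Appendix~\ref{app} lists the bounds on $\varphi_t$ that we use.

\section{Notation, strategy and proof of Theorem~\ref{th:main}}\label{sec:2}

\subsection{Notation and preliminaries}

We may assume that $N$ is large and, by complex conjugation, that $t\ge0$. Put $\eps=N^{-1/4}$. From now on lengths are measured in units of $\eps^2$ and times in units of $\eps^4$. Then $H_N$ becomes $H^{(N)}$, where
\[
H^{(n)}=\cK+\cV,\qquad\cK=\sum_{i=1}^n-\Delta_i,\qquad\cV=\sum_\alpha V_\alpha,
\]
and $\alpha$ runs over the triples of particles. The function $\phi_t(x)=\eps\varphi_{\eps^4t}(\eps^2x)$ solves \eqref{eq:GP}, and $\|\phi_t\|_2^2=N$. By Appendix~\ref{app},
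\begin{equation}\label{eq:g}
g(t):=\|\varphi_{\eps^4t}\|_{W^{4,\infty}}\lesssim1,\qquad\int\eps^4g^2\,dt\lesssim1 .
\end{equation}
Implicit constants never depend on $N$ or $t$. We fix a smooth radial cutoff $\chi$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$.

For $m$ points we write $\bar x$ for the centre of mass and $X=(x_i-\bar x)_i$, so that $H^{(m)}=h_m-\Delta_{\bar x}/m$. As $V\ge0$, the Green function of $h_m$ lies between $0$ and the free one, which is a multiple of $|X-X'|^{5-3m}$. We have $h_3\omega=V$ and, by \cite{NRT},
\begin{equation}\label{eq:omega}
0\le\omega\lesssim\jb X^{-4},\qquad|\nabla\omega|\lesssim\jb X^{-5}.
\end{equation}

Let $\cF$ be the bosonic Fock space, with vacuum $\Omega$ and number operator $\cN$. Put $\Lambda=\cN+1$, $\cF^{\le n}=\1(\cN\le n)\cF$ and $\mathbb H=\bigoplus_nH^{(n)}$. A \emph{kernel} of type $(p,q)$ is a bounded operator $e:L^2(\R^{3q})\to L^2(\R^{3p})$. Its variables are called \emph{legs}, and
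\[
\Op(e)=\int e(x;y)\,a^*_{x_1}\cdots a^*_{x_p}a_{y_1}\cdots a_{y_q},\qquad\|\Op(e)\xi\|\lesssim\|e\|\,\|\Lambda^{(p+q)/2}\xi\| .
\]
The kernel is \emph{mixed} if $p,q\ge1$. Otherwise it is \emph{pure}, and $\|e\|$ is its $L^2$ norm. A \emph{Wick polynomial} is a finite sum of operators $\Op(e)$. Its kernels may depend on $N$ and $t$, but its degree may not.

By Wick's theorem, a commutator is a sum of \emph{contractions} $e\circ e'$, in which some annihilation legs of one kernel are integrated against creation legs of the other. We have $\|e\circ e'\|\le\|e\|\|e'\|$. An iterated commutator is a sum over connected graphs of contractions.

\subsection{Fluctuations around the condensate}

Let $W_t=\exp(a^*(\phi_t)-a(\phi_t))$. Let $L_{pq}$ be the part of type $(p,q)$ of
\[
\frac16\int V\prod_{i=1}^3\big(a^*_{x_i}+\overline{\phi_t(x_i)}\big)\prod_{i=1}^3\big(a_{x_i}+\phi_t(x_i)\big)-\frac b2\big(a^*(|\phi_t|^4\phi_t)+\hc\big).
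\]
We use the same symbol for its kernel, and we call $L_{pq}$ a \emph{root} of order $d=6-p-q$. Thus $L_{33}=\cV$. Up to a real function of time, $W_t^*(\mathbb H-\ui\partial_t)W_t$ equals
\[
\cG_0=\cD+\sum_{1\le p+q\le5}L_{pq},\qquad\cD=\cK+\cV-\ui\partial_t .
\]
Identities containing $\cK-\ui\partial_t$ are read in the interaction picture of $\cK$. There, all our vectors are absolutely continuous in $t$ and lie in the domain of every power of $\Lambda$.

The following constants replace energy estimates. Let $\mathsf C_n\in[1,\infty]$ be minimal such that
\[
\|\cV^{1/2}e^{-\ui tH^{(m)}}u\|_{L^2(\R;L^2)}\le\mathsf C_n\|u\|\qquad\text{for all }m\le n,\ u\in L^2(\R^{3m}).
\]

\begin{proposition}[Smoothing]\label{prop:kato}
Under Assumption~\ref{ass}, $\mathsf C_n<\infty$ for every $n$. If $V$ is monotone, then $\mathsf C_n\le Cn^C$.
\end{proposition}

\begin{proposition}[Main estimate]\label{prop:main}
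There are $\kappa\in(0,1/20)$ and an integer $n_1$ with the following property. Let $M=N^{2\kappa}$, $n+\mathsf C_{n+n_1}\le N^\kappa$ and $\xi\in\cF^{\le n}$. For every $t\ge0$ there is $\Xi_t\in\cF^{\le M}$ such that, with constants independent of $n$,
\[
\|e^{-\ui t\mathbb H}W_0\xi-W_t\Xi_t\|\lesssim N^{-1}\|\xi\|,\qquad\|\Lambda^{3/4}\Xi_t\|\lesssim\|\Lambda^{3/4}\xi\| .
\]
\end{proposition}

The idea is that excited particles stay close to each other only for a microscopic time. A term of $\cG_0$ that needs two of them to be close therefore has a much smaller effect than its norm suggests. We remove the terms that are still too large, and that change $\cN$, by four unitary transformations.

The first creates static correlations among up to five particles. Its cubic part comes from \cite{NRT,TV}, and quartic correlations appear in \cite{Brooks}. The second correlates an excitation with two condensate particles. The third is a time-dependent Bogoliubov transformation, as in \cite{GMM}. The fourth describes the fast triples that are emitted while the correlations form. What remains is solved by a Dyson series of fixed length, so that only $n+n_1$ particles are involved.

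\subsection{Proof of Theorem~\ref{th:main}}

Factorise $\cF$ into the Fock space of the condensate mode, with number states $|j\rangle$, and that of its orthogonal complement. The operator $W_t$ acts on the first factor only. The real numbers $c_{kj}=\langle N-k|W_t|j\rangle$ do not depend on $t$. They satisfy
\[
c_{k0}^2=e^{-N}\frac{N^{N-k}}{(N-k)!},\qquad\sqrt{j+1}\,c_{k,j+1}+\sqrt j\,c_{k,j-1}=-\frac{j+k}{\sqrt N}\,c_{kj},
\]
where the recursion follows by commuting the number operator of the mode through $W_t$. Let $j,k\le M$. Stirling's formula gives $c_{k0}=(2\pi N)^{-1/4}(1+o(1))$. The recursion gives $c_{kj}/c_{k0}=\pi_j+O(M^2N^{-1/2})$, with $\pi_{2i+1}=0$ and $\pi_{2i}^2=4^{-i}\binom{2i}i$. Hence
\begin{equation}\label{eq:c}
c_{kj}^2\lesssim N^{-1/2}(j+1)^{-1/2},\qquad\sum_{j\le k}c_{kj}^2\gtrsim N^{-1/2}(k+1)^{1/2}.
\end{equation}

Let $n_N$ be the largest $n$ with $2n+\mathsf C_{2n+n_1}\le N^\kappa$. By Proposition~\ref{prop:kato}, $n_N\to\infty$, and $n_N\ge N^\theta$ if $V$ is monotone. Write $\Psi=\1(\cN_+\le n_N)\Psi_{N,0}=\sum_k|N-k\rangle\otimes\psi_k$ and put
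\[
\xi=\sum_k\Big(\sum_{j\le k}c_{kj}^2\Big)^{-1}\sum_{j\le k}c_{kj}|j\rangle\otimes\psi_k\in\cF^{\le2n_N}.
\]
With $P_N=\1(\cN=N)$ we have $P_NW_0\xi=\Psi$, and \eqref{eq:c} gives $\|\Lambda^{3/4}\xi\|^2\lesssim N^{1/2}\langle\Psi,(\cN_++1)\Psi\rangle$.

Conversely, let $\Xi=\sum|j\rangle\otimes\Xi_{jk}\in\cF^{\le M}$, where $\Xi_{jk}$ has $k$ particles. The component of $P_NW_t\Xi$ with $k$ excitations is $\sum_jc_{kj}\Xi_{jk}$. Since $\sum_j(j+1)^{-1/2}(j+k+1)^{-3/2}\lesssim(k+1)^{-1}$, the Cauchy--Schwarz inequality gives
\[
\|(\cN_++1)^{1/2}P_NW_t\Xi\|^2\lesssim N^{-1/2}\|\Lambda^{3/4}\Xi\|^2 .
\]
We apply $P_N$ to Proposition~\ref{prop:main} and use $\cN_+\le N$ on the error. This shows that the expectation of $\cN_+$ in $e^{-\ui tH^{(N)}}\Psi$ is at most $C\langle\Psi,(\cN_++1)\Psi\rangle\le C(N\delta_N(0)+1)$. Using $\cN_+\le N$ also on the evolution of $\Psi_{N,0}-\Psi$, we obtain \eqref{eq:main}. \qed

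\subsection{Proof of Corollary~\ref{cor}}

Only the lower bound remains. The map $\Pi=c_{00}^{-1}P_NW_0$ is uniformly bounded on $\cF^{\le6}$ by \eqref{eq:c}, and $\Pi\Omega=\Psi_{N,0}$. Moreover $H^{(N)}\Pi=\Pi W_0^*\mathbb HW_0$, and on $\cF^{\le3}$
\[
W_0^*\mathbb HW_0=\cK+\cV+L_{30}+L_{03}+E+O(\eps)
\]
with a number $E=O(1)$. Let $f=\chi(X/\ell)\phi_0(\bar x)^3$, with $\ell$ fixed so that the cutoff is $1$ on the support of $V$, and let $\Theta=\Pi\Op(f)\Omega$. Projecting one leg of $f$ or of $L_{30}$ onto the condensate gives a kernel of norm $O(\eps^3)$. Therefore
\[
\langle\Theta,\Psi_{N,0}\rangle\to0,\qquad\langle\Theta,H^{(N)}\Psi_{N,0}\rangle\to\|\varphi_0\|_6^6\int V>0,
\]
while $\Theta$, $H^{(N)}\Theta$ and $H^{(N)}\Psi_{N,0}$ are bounded. By Taylor's formula, $|\langle\Theta,e^{-\ui\tau H^{(N)}}\Psi_{N,0}\rangle|\ge c$ for some fixed $\tau>0$.

Since $|\langle\varphi_{\tau/N},\varphi_0\rangle|\ge1-CN^{-2}$, the vector $\Theta$ is also asymptotically orthogonal to the pure condensate at time $\tau$. So at that time the probability of having at least one excitation is bounded below. \qed

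\section{Analysis of fluctuations}\label{sec:3}

Here we prove Proposition~\ref{prop:main}. The exponent $\kappa$ is chosen last, after the degrees of all Wick polynomials have been fixed. The letter $c$ denotes positive exponents that do not depend on $\kappa$.

\subsection{Negligible terms}

Let $w(x)=\jb x^{-5/3}$ and $w_{ij}=w(x_i-x_j)$. For $\psi\in L^2(\R^{3m})$, $m\geq0$, define
\[
|\psi|_t^2=\sum_{i<j}\|w_{ij}\psi\|^2+\sum_i\big(\|B_{t,i}\psi\|^2+\|U_t(x_i)\psi\|^2\big)+\rho(t)^2\|\psi\|^2 ,
\]
and extend this to $\cF$ by summing over the sectors. Here $B_t$ is a bounded operator from $L^2(\R^3)$ to another Hilbert space, fixed in Section~\ref{sec:31}. The functions $U_t$ and $\rho$ are fixed in Section~\ref{sec:rad}. They will satisfy
\begin{equation}\label{eq:adm}
\begin{gathered}
\eps^2g\le\rho\lesssim1,\qquad\|\rho\|_{L^2_t}\lesssim1,\qquad\|U_t\|_2+\|U_t\|_\infty\lesssim1,\\
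\|B_t\|\lesssim g,\qquad\|B_te^{\ui t\Delta}u\|_{L^2_t}\lesssim\eps^{1/3}\|u\| .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:lin}
Assume \eqref{eq:adm}, and let $A(t)$ be self-adjoint on $L^2(\R^3)$ with $\int\|A\|\,dt\lesssim1$. Let $u$ solve $(\cD+\dG(A))u=F_1+F_2$ in $\cF^{\le n}$ or in $L^2(\R^{3n})$, where $|\langle\psi,F_2(t)\rangle|\le f(t)|\psi|_t$ for all $\psi$. For every fixed $J$, uniformly in $n\geq1$,
\[
\sup_t\|u\|+\big\||u|_t\big\|_{L^2_t}\lesssim(n\mathsf C_n)^C\big(\|u(0)\|+\|F_1\|_{L^1_tL^2}+\|f\|_{L^2_t}\log N+N^{-J}\|F_2\|_{L^1_tL^2}\big).
\]
\end{lemma}

The proof is in Section~\ref{sec:lin}. We call a Wick polynomial $\cE$ \emph{negligible} if, for some fixed $c,k>0$,
\begin{equation}\label{eq:neg}
|\langle\xi',\cE\xi\rangle|\lesssim\eps^c|\Lambda^k\xi'|_t|\Lambda^k\xi|_t,\qquad\|\cE\xi\|\lesssim N^k\rho\,|\Lambda^k\xi|_t .
\end{equation}
The second bound serves only to make errors integrable in time. Condition \eqref{eq:neg} holds if and only if each symmetrised kernel satisfies it without the factors $\Lambda^k$. Indeed, $|\cdot|_t$ is a Hilbert seminorm, so bounds on a kernel persist when spectator variables are added. For the converse, test between the $q$- and $p$-particle sectors and use induction on $p+q$.

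A kernel $e$ and its adjoint are negligible in each of the following cases:
\begin{enumerate}
\item[(N1)] $\|e\|\lesssim\eps^{4+c}g^2$; we then call $e$ \emph{small};
\item[(N2)] $\|w_{12}^{-1}e\|\lesssim\eps^{2+c}g^2$;
\item[(N3)] $\|w_{12}^{-1}ew_{12}^{-1}\|\lesssim\eps^cg$;
\item[(N4)] $e$ is pure, has at least two legs, and $\|\jb X^{9/10}e\|\lesssim\eps^3g^2$.
\end{enumerate}
The first three follow from $\rho\ge\eps^2g$. In (N4), the part with $|X|>\eps^{-6/5}$ satisfies (N1) and the rest satisfies (N2). In particular $L_{32},L_{22},L_{21}$ and their adjoints are negligible.

We write $\equiv$ for equality up to a negligible polynomial and a real function of time. We put $\ad_KO=[O,K]$ and $O^K=\sum_{j\le J}\ad_K^jO/j!$. The next three subsections hold for any fixed $J\ge2$.

\subsection{Removing static correlations}

For a kernel $e$ with $m$ legs, define $e^\flat$ on $(\mathbb Z^3)^m$ by restricting each leg to a unit cube and taking the norm. The values of $e^\flat$ are the \emph{blocks} of $e$. For $m\ge2$, let $\tn e$ be the largest $\ell^2$ operator norm of $e^\flat$ over all splittings of the legs into two nonempty groups. For mixed kernels, $\|e\|\le\tn e$. We call $e$ \emph{local} if its legs are within a bounded distance of each other. Then $\tn e\lesssim\sup e^\flat$.

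For an $L^2$ kernel $k$, let $\|k\|_\times$ be the largest operator norm of $k$ itself over the same splittings. Let $\nu(k)$ be the supremum of the $L^2$ norms of $k$ with one leg restricted to a unit cube. For pure $k$ we have $\nu(k),\|k\|_\times\le\tn k\le\|k\|$. If $k$ is supported in $|X|\le\ell$, $\ell\ge1$, a decomposition into cubes of side $\ell$ gives
\begin{equation}\label{eq:dyadic}
\tn k\lesssim\ell^{3/2}\nu(k).
\end{equation}
For pure $k$ with at least two legs we use two rules.
\begin{enumerate}
\item[(C1)] If $e$ is pure and $k$ keeps a leg in $e\circ k$, then $\|e\circ k\|_{L^2}\le\|e\|\|k\|_\times$.
\item[(C2)] If both $e$ and $k$ keep a leg, then $\tn{e\circ k}\le\tn e\,\tn k$. If $e$ is local and $k$ keeps no leg, then $e\circ k$ is local with blocks $\lesssim\tn e\,\nu(k)$.
\end{enumerate}
Only the first part of (C2) needs a proof. A splitting divides the free legs of $e$ into $A_1,A_2$ and those of $k$ into $B_1,B_2$. Exchanging the indices if necessary, we may assume that $A_1$ and $B_2$ are nonempty. Then $(e\circ k)^\flat$ is dominated by the product of $e^\flat$, acting from $A_1$ to $A_2$ and the contracted legs, with $k^\flat$, acting from the contracted legs and $B_1$ to $B_2$.

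Let $\sD$ be $\eps^{-2}$ times the derivative under simultaneous translation of all legs. It commutes with $H^{(m)}$ and obeys the Leibniz rule for contractions. The Sobolev inequality in $x_1$, at fixed $x_i-x_1$, gives
\begin{equation}\label{eq:sob}
\sup_x\|k(x,\cdot)\|_{L^2}\lesssim\eps^3\sum_{j\le2}\|\sD^jk\|_{L^2}.
\end{equation}
A kernel $\beta$ with one leg is \emph{regular} if $\|\sD^j\beta\|\lesssim\eps^4g^2$ for $j\le2$. The roots are local with blocks $\lesssim(\eps g)^d$, and the pure ones have norm $\lesssim\eps^{d-3}g^2$. The same holds after applying $\sD$ or $\sD^2$.

For a mixed root $L$, let $L[k]$ be the symmetric kernel of the pure creation part of $[L,\Op(k)]$. Thus $\cV[k]=\cV k$, and the pure part of $[\cD,\Op(k)]$ has kernel $(H^{(m)}-\ui\partial_t)k$. We now define five kernels.

\medskip\noindent\emph{Triples.} Let $k_3=-\frac16\chi(\eps^{3/2}X)\omega(X)\phi(\bar x)^3$. Then
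\begin{equation}\label{eq:k3}
\begin{aligned}
6\big(L_{30}+(H^{(3)}-\ui\partial_t)k_3\big)={}&V\big(\phi^{\otimes3}-\phi(\bar x)^3\big)+\big([\Delta,\chi(\eps^{3/2}\cdot)]\omega\big)\phi(\bar x)^3\\
&+\chi(\eps^{3/2}X)\,\omega\,(\tfrac13\Delta+\ui\partial_t)\phi^3(\bar x).
\end{aligned}
\end{equation}
By \eqref{eq:omega}, the second term has norm $\lesssim\eps^{9/2}g^2$. The other two have norm $\lesssim\eps^4g^2$, also with the weight $\jb X^{9/10}$, and $\tn{\cdot}\lesssim\eps^6$. For the first we used that the linear Taylor terms at $\bar x$ cancel. So \eqref{eq:k3} is negligible.

For $p=1,2$, the kernel $L_{p3}[k_3]$ arises from the $V$-term of $L_{p0}$ by replacing $\phi^{\otimes3}$ with $-\omega\phi(\bar x)^3$. Moving an argument of $\phi$ by a bounded distance produces an error of relative size $\eps^2$. By the definition of $b$, it follows that
\begin{equation}\label{eq:12}
L_{10}+L_{13}[k_3]\ \text{is regular},\qquad L_{20}+L_{23}[k_3]=v(x_1-x_2)\Phi(\bar x)+e_2 .
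\end{equation}
Here $v=\frac12\int V(1-\omega)\,dx_3$, $\Phi=|\phi|^2\phi^2$, and $e_2$ is local with $\|e_2\|\lesssim\eps^3g^2$.

\medskip\noindent\emph{Pairs.} Let $\eta=(-2\Delta)^{-1}v$ and $v_\ell=-2\Delta\big((1-\chi(\cdot/\ell))\eta\big)$. Then $|\eta|\lesssim\jb x^{-1}$, $|\nabla\eta|\lesssim\jb x^{-2}$ and $|v_\ell|\lesssim\ell^{-3}\1(|x|\le2\ell)$ for large $\ell$. With $\ell_2=\eps^{-7/8}$ put
\[
k_2=-(\chi(\cdot/\ell_2)\eta)(x_1-x_2)\Phi(\bar x),\qquad\sigma=v_{\ell_2}(x_1-x_2)\Phi(\bar x).
\]
Then $\|\sigma\|\lesssim\eps^{37/16}g^2$, $\|\sD^j\sigma\|_\times\lesssim\eps^4g^2$ for $j\le2$, and
\begin{equation}\label{eq:k2}
v\Phi+(H^{(2)}-\ui\partial_t)k_2=\sigma+\text{small}.
\end{equation}
The restriction of $k_2$ to bounded $X$ has norm $\lesssim\eps g^2$ and blocks $\lesssim\eps^4g^2$.

\medskip\noindent\emph{Higher orders.} Define, in this order,
\begin{equation}\label{eq:s}
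\begin{aligned}
s_4&=L_{32}[k_3],&k_4&=-h_4^{-1}s_4,\\
s_3&=L_{22}[k_3]+L_{32}[k_2]+L_{23}[k_4],&k_3'&=-h_3^{-1}s_3,\\
s_5&=\1(|X|\le\eps^{-1/30})L_{31}[k_3]+L_{32}[k_4],\quad&k_5&=-h_5^{-1}s_5 .
\end{aligned}
\end{equation}
We claim that each source $s$ with $m$ legs and its solution $k$ satisfy
\begin{equation}\label{eq:point}
|s|\le\eps^a\gamma(\eps^2\bar x)\sum_y\lambda_y\1(|X-y|\le1),\qquad|k|\lesssim\eps^a\gamma(\eps^2\bar x)\sum_y\lambda_y\jb{X-y}^{5-3m}.
\end{equation}
Here $y$ runs over a lattice, $\sum\jb y^{9/10}\lambda_y\lesssim1$, $\|\gamma\|_2+\|\gamma\|_\infty\lesssim g^2$, and $a=4,5,\frac{49}{10}$ for $s_4,s_3,s_5$ respectively. The same bounds hold after applying $\sD$, $\sD^2$ or $\eps^{-4}\partial_t$.

The second bound follows from the first by the bound on the Green function. For the first, $\gamma$ is provided by Appendix~\ref{app}, and it remains to check the sum over $y$. The kernel $L_{32}[k_2]$ is local. In $L_{32}[k_3]$ and $L_{22}[k_3]$ two legs of $k_3$ are tied together, and $\jb x^{-4+9/10}\in L^1(\R^3)$. In the terms with $k_4$ at least two legs are tied together, and $\jb x^{-7+9/10}\in L^1(\R^6)$. The truncated kernel $L_{31}[k_3]$ has size $\eps^5$ and loses $\int_{|x|\le C\eps^{-1/30}}\jb x^{-4+9/10}d^6x\lesssim\eps^{-1/10}$. This proves the claim.

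In each of the three cases, $s+(H^{(m)}-\ui\partial_t)k=-(\Delta_{\bar x}/m+\ui\partial_t)k$ is therefore small. We call $k_3,k_2,k_4,k_3',k_5$ the \emph{clusters}. Together with their first two $\sD$-derivatives, they are bounded by $Cg^2$ times the following entries:
\begin{equation}\label{eq:table}
\begin{array}{c|ccccc}
&k_3&k_2&k_4&k_3'&k_5\\\hline
\|k\|&1&\eps^{9/16}&\eps&\eps^2&\eps^{19/10}\\
\tn k&\eps^{9/4}&\eps^{9/4}&\eps^4&\eps^{25/8}&\eps^{49/10}
\end{array}
\end{equation}
Except for $k_2$, the first row also holds with the weight $\jb X^{9/10}$. For the second row, sum \eqref{eq:dyadic} over dyadic shells in $|X|$. For $k_4$ and $k_5$ this is done for each term of \eqref{eq:point}, since translating the legs separately changes $\tn\cdot$ by a bounded factor. For $k_3'$, use \eqref{eq:dyadic} and \eqref{eq:sob} on $|X|\le\eps^{-5/4}$ and the weighted norm outside.

\begin{lemma}\label{lem:static}
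Let $K=\sum_k\Op(k)-\hc$, summed over the clusters. There is a regular $\beta$ such that
\[
\cG_1:=\cG_0^K\equiv\cD+L_{31}+L_{13}+L_{11}+\cQ,\qquad\cQ=\Op(\sigma)+\Op(\beta)+\hc
\]
\end{lemma}

\begin{proof}
Small kernels stay small under contraction with clusters, so we may discard them at once. Every contraction with a cluster carries a factor $g^2$, which we do not write.

\medskip\noindent\emph{Step 1: contractions of pure kernels.} Consider the pure roots, the kernels $L[k]$ and the kernels $(\cK-\ui\partial_t)k$. Each is a sum of kernels $f$ of the following types:
\begin{enumerate}
\item[(I)] local with three legs, $\|f\|\lesssim1$, $\tn f\lesssim\eps^3$; these are $L_{30}$ and $\cV k_3$;
\item[(II)] local with two legs, $\|f\|\lesssim\eps$, $\tn f\lesssim\eps^4$; these are $L_{20}$, $L_{23}[k_3]$ and $v\Phi$;
\item[(III)] four legs, $\|f\|\lesssim\eps$, $\tn f\lesssim\eps^4$; these are $s_4$ and $\cV k_4$;
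\item[(IV)] $\|f\|\lesssim\eps^{19/10}$, and $\tn f\lesssim\eps^{4+c}$ if $f$ has at least three legs.
\end{enumerate}
Indeed, $\cV k_3'$ and $L_{32}[k_2]$ are local with norm $\lesssim\eps^2$ and blocks $\lesssim\eps^5$. All other $L[k]$ not listed are of type IV by \eqref{eq:table}, because $\|L[k]\|\lesssim\eps^d\|k\|$ and $\tn{L[k]}\lesssim\eps^d\tn k$. For $(\cK-\ui\partial_t)k$ we use the equations that the clusters solve.

We claim that every contraction of such an $f$ with the adjoint of a cluster $k$ is constant, small or regular, and that for type IV it is constant or small.

If both kernels keep a leg, the result is mixed, with norm $\lesssim\eps^{19/10+9/4}$ by (C2).

If only $f$ keeps a leg, then $f$ has at least three legs and (C1) gives the bound $\tn f\,\|k\|$. This is small with two exceptions. Type III with $k_3$ gives one leg and norm $\lesssim\eps^4$. So does type I with $k_2$, because only the local part of $k_2$ enters.

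If only $k$ keeps a leg, the bound is $\|f\|\,\tn k$, which is again small with two exceptions. Type I with $k_4$ gives one leg and norm $\lesssim\eps^4$. So does type II with $k_3$, because $\tn{\1(|x_1-x_2|\le C)k_3}\lesssim\eps^3$ by \eqref{eq:dyadic}.

The four exceptions are regular by the Leibniz rule. This proves the claim.

\medskip\noindent\emph{Step 2: the first commutator.} Call a root \emph{hard} if $d\le1$; it then has at least two legs on each side. By (C2), a mixed term of $\ad_K\cG_0$ has norm $\lesssim\eps^{d+9/4}$. It is small unless the root is hard. In that case one side of the root is untouched and (N2) applies.

Terms coming from pure roots are covered by Step 1. It remains to consider the kernels $L_{pq}[k]$ with $d\ge1$, whose norm is $\lesssim\eps^d\|k\|$. For $p\ge2$, (N2) applies to all those not occurring in \eqref{eq:12} or \eqref{eq:s}, and to the part of $L_{31}[k_3]$ left out of $s_5$. For $p=1$, (N4) applies if $k\ne k_2$ and there are at least two legs. Of the other kernels, $L_{11}[k_2]$ is small, $L_{12}[k_2]$ and $L_{13}[k_3']$ are regular, and $L_{13}[k_3]$ occurs in \eqref{eq:12}. By \eqref{eq:k3}--\eqref{eq:s}, the operator $\cG_0+\ad_K\cG_0$ thus has the asserted form.

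\medskip\noindent\emph{Step 3: higher commutators.} By Step 1, the pure terms of $\ad_K\cG_0$ contribute constant, small or regular terms to $\ad_K^2\cG_0$. The remaining graphs consist of a hard root $L$ and two clusters $k,k'$, each creating or annihilating, with $L\circ k$ mixed. There are three cases.

(a) The cluster $k'$ is not attached to $L$. Then $\nu(k\circ k')\lesssim\eps^{3+9/4}$ by (C1) and \eqref{eq:sob}. The root keeps a leg on each side, so its restrictions to different unit cubes give almost orthogonal operators. The graph has norm $\lesssim\nu(k\circ k')$ and is small.

(b) Both clusters are attached to $L$, one creates and one annihilates, and the graph is pure. Taking adjoints if necessary, the creating cluster absorbs all annihilation legs of $L$. The graph is then one of the contractions of Step 1.

(c) Both are attached to $L$, and either the graph is mixed or both clusters are of the same kind. Then the free legs do not all belong to one cluster. If some cluster has a free leg, we contract it last and apply (C2) twice. Otherwise the graph is local with blocks $\lesssim\nu(k)\nu(k')$. In both situations $\tn\cdot\lesssim\eps^{9/2}$, so a mixed graph is small. A pure graph has norm at most $\|L\circ k\|\|k'\|\lesssim\eps^{9/4}$, and one side of its root is untouched. It satisfies (N2) and is of type IV.

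Hence every term of $\ad_K^2\cG_0$ is constant, regular or negligible, and those that are neither constant nor small are of type IV. By Step 1, all higher commutators are constant or small.
\end{proof}

\subsection{Correlating an excitation with the condensate}\label{sec:31}

Fix $\mu\in C_c^\infty(\R^3)$ with $\int\mu=1$, and write $\chi_1=\chi(\eps^{1/2}X)$. Define a kernel of type $(3,1)$ by
\[
k_{31}u=-\tfrac12\chi_1\omega(X)\,\phi(\bar x)^2\,(\mu*u)(\bar x),\qquad K'=\Op(k_{31})-\hc
\]
Its norm is $\lesssim\eps^2g^2$, and its legs are within distance $C\eps^{-1/2}$ of each other.

\begin{lemma}\label{lem:31}
There are a family $B_t$ satisfying \eqref{eq:adm} and a self-adjoint $A(t)$ with $\|\sD^jA\|\lesssim\eps^4g^2$ for $j\le2$, such that $\cG_2:=\cG_1^{K'}\equiv\cD+\dG(A)+\cQ$. Moreover $\|B_tu\|\lesssim\eps^{4/3}g^2\|\nabla u\|$.
\end{lemma}

\begin{proof}
The root $L_{31}$ maps $u$ to $\frac12V\phi(x_2)\phi(x_3)u(x_1)$. The part of type $(3,1)$ of $L_{31}+[\cD,K']$ has kernel $L_{31}+(H^{(3)}-\ui\partial_t)k_{31}+k_{31}\Delta$. We expand it using $h_3\omega=V$, and we note that
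\[
\|\jb X^{5/3}\chi_1\omega\|_2\lesssim\eps^{-1/3},\qquad\|\jb X^{5/3}[\Delta,\chi_1]\omega\|_2\lesssim\eps^{2/3}.
\]
Hence (N2) applies to all terms in which a derivative or a difference falls on $\phi$ or on $\chi_1$. What remains is
\[
e'u=\tfrac12\phi(\bar x)^2\Big(V\cdot\big(u(x_1)-\mu*u(\bar x)\big)-\tfrac23\chi_1\omega\,\Delta\mu*u(\bar x)\Big).
\]
For fixed $X$ this is $\phi^2m_X(-\ui\nabla)u$, with $|m_X(p)|\lesssim(V+\chi_1\omega)(X)\min(1,|p|)$.

Divide space-time into boxes of side $\eps^{-2}$ and duration $\eps^{-4}$. If $|m(p)|\le|p|^{1/2}$, the local smoothing estimate \eqref{eq:free} on each box and \eqref{eq:cubes} give
\[
\int\|\phi_t^2\,m(-\ui\nabla)e^{\ui t\Delta}u\|^2dt\lesssim\eps^4\eps^{-2}\|u\|^2 .
\]
Therefore $B_t=\eps^{-1/3}w_{12}^{-1}e'$ has the stated properties. The kernel $e'$ and its adjoint are negligible, since $|\langle\psi,e'u\rangle|\le\eps^{1/3}\|w_{12}\psi\|\|B_tu\|$ and $\|e'\|\lesssim g^2$.

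The other terms of $[\cV,K']$ have at least two legs on each side. They satisfy (N3), because the two weights cost $\eps^{-5/3}$. With $S=L_{31}+L_{13}$ we have shown that $[\cD,K']\equiv-S$.

The kernels of $[S,K']$ are mixed, have norm $\lesssim\eps^4g^2$, and have their legs within distance $C\eps^{-1/2}$. They satisfy (N2) unless they are of type $(1,1)$. Let $\dG(A)$ be $L_{11}$ plus the part of type $(1,1)$ of $\frac12[S,K']$. The commutators of $K'$ with $L_{11}$, $\dG(A)$ and $\cQ$ are small. Finally, commutation with $K'$ preserves negligibility, because $\|k_{31}\|\lesssim\rho$ implies $|\Lambda^kK'\xi|_t\lesssim|\Lambda^{k+3}\xi|_t$. Summing the series proves the lemma.
\end{proof}

\subsection{Soft pairs and emitted triples}\label{sec:rad}

Put $h=-\Delta+A$. Let $Y$ be the Bogoliubov transformation that solves
\[
\ui\partial_tY=(\dG(h)+\cQ)Y-Y\dG(h),\qquad Y(0)=1 .
\]
It exists because $\sigma$ and $\beta$ are square integrable. We have $Y^*a_xY=a_x+Z_x$ with $Z_x=\int(\sfp(x,y)a_y+\sfq(x,y)a_y^*)\,dy+\alpha(x)$. The kernels vanish at $t=0$ and solve
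\[
\ui\dot\sfp=h\sfp-\sfp h+2\sigma\bar\sfq,\qquad\ui\dot\sfq=h\sfq+\sfq\bar h+2\sigma(1+\bar\sfp),\qquad\ui\dot\alpha=h\alpha+2\sigma\bar\alpha+\beta .
\]
The emitted triples are described by
\[
\ui\partial_tr=(H^{(3)}+\dG(A))r,\qquad r(0)=-k_3(0),\qquad R=\Op(r)-\hc
\]
The initial value cancels the only part of $K$ whose norm does not tend to zero. For a kernel $k$ write $z_k(x)=\|k(x,\cdot)\|_{L^2}$.

\begin{lemma}\label{lem:back}
One can choose $\rho$ as in \eqref{eq:adm} so that
\begin{align}
\|z_k\|_2\lesssim1,\quad\|z_k\|_\infty\lesssim\min(\eps^3,\rho),\quad\|B_{t,1}k\|_{L^2}&\le\rho&&\text{for }k=\sfp,\sfq,\alpha,r,\label{eq:z1}\\
\|z_{w_{12}k}\|_2\le\rho,\quad\|z_{w_{12}k}\|_\infty&\lesssim\eps^3\rho&&\text{for }k=\sfq,r.\label{eq:z2}
\end{align}
Moreover $\|r\|_\times\lesssim\eps^{9/4}$.
\end{lemma}

\begin{proof}
Let $j\le2$ and $\sfq_0=-2\big((\chi(\eps^2\cdot)-\chi(\cdot/\ell_2))\eta\big)(x_1-x_2)\Phi(\bar x)$. Then $\|\sD^j\sfq_0\|\lesssim g^2$, $\|\nabla\sfq_0\|\lesssim\eps$ and
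\[
\|w_{12}\sD^j\sfq_0\|\lesssim\eps\ell_2^{-7/6}g^2\le\eps^2g^2,\qquad\|\sD^j\big((H^{(2)}-\ui\partial_t)\sfq_0+2\sigma\big)\|\lesssim\eps^4g^2 .
\]
By \eqref{eq:g} and Gr\"onwall's lemma, $\sD^j\sfp$, $\sD^j(\sfq-\sfq_0)$, $\sD^j\alpha$ and $\sD^jr$ are bounded in $L^2$. They solve the corresponding equations with $A=\sigma=\beta=0$, up to sources that are bounded in $L^1_tL^2$.

We apply Lemma~\ref{lem:lin} with $n\le3$, taking for $U_t$ the indicator function of an arbitrary time-dependent unit cube. For $\sfp$ we use it in the first variable only, where the unitary evolution of the second plays no role. We conclude that the following are bounded in $L^2_t\cap L^\infty_t$: the quantities $\|B_{t,1}k\|$, the supremum over unit cubes of the $L^2$ norm of $z_{\sD^jk}$, and $\|w_{12}\sD^jk\|$ for $k=\sfq,r$. The contribution of $\sfq_0$ to each is $\lesssim\eps^2g^2$. Let $\rho$ be the sum of these quantities and $\eps^2g$. Then \eqref{eq:z1} and \eqref{eq:z2} follow from \eqref{eq:sob} and the Sobolev inequality on unit cubes.

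For the last claim, let $f\in L^2(\R^3)$ and $G\in L^2(\R^6)$ be normalised and evolve with $\dG(h)$. Then
\[
|\partial_t\langle f\otimes G,r\rangle|=|\langle f\otimes G,Vr\rangle|\lesssim\|w_{12}G\|\,\|z_{w_{12}r}\|_\infty .
\]
By Lemma~\ref{lem:lin} and \eqref{eq:z2}, the time integral is $\lesssim\eps^3$. Hence $\|r\|_\times\le\|k_3(0)\|_\times+C\eps^3$.
\end{proof}

We now fix $U_t\ge0$ by $U_t^2=\rho^{-2}\,\1(|\cdot|\le C)*(z^2_{w_{12}\sfq}+z^2_{w_{12}r})$, where $C$ exceeds the range of $V$. It satisfies \eqref{eq:adm} by \eqref{eq:z2}.

\begin{lemma}\label{lem:rad}
Both $\cG_3:=Y^*\cG_2Y$ and $\cG_4:=\cG_3^R$ are $\equiv\cD+\dG(A)$. Moreover $\|\Lambda^kY\xi\|\lesssim\|\Lambda^k\xi\|$ for all $k\ge0$.
\end{lemma}

\begin{proof}
The moment bound holds for integer $k$ because $Y^*\cN Y$ is a quadratic Wick polynomial with bounded kernels. It follows for all $k$ by interpolation.

Consider $w(x-y)a_xa_y$, $B_ta$ and $U_ta$ as maps from $\cF$ to $\cF$-valued $L^2$ functions. Under conjugation by $Y$, the product $a_xa_y$ changes by
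\[
Z_xa_y+Z_ya_x+Z_xZ_y+\sfq(y,x).
\]
Its commutator with $R$ consists of terms $\Op(r(x,\cdot,\cdot))a_y$ and $\Op(r(x,y,\cdot))$. By Lemma~\ref{lem:back} and $w\in L^2$, the change of each of the three maps under $Y$, and its commutator with $R$, is bounded by $C\rho\Lambda^2$. This remains true with additional powers of $\Lambda$ on both sides. Consequently
\begin{equation}\label{eq:tame}
|\Lambda^kY\xi|_t+|\Lambda^kR\xi|_t\lesssim|\Lambda^{k+2}\xi|_t,\qquad|r\otimes\psi|_t\lesssim|\psi|_t .
\end{equation}
So conjugation by $Y$ and commutation with $R$ preserve negligibility.

By the equations for $Y$ and $r$, it remains to treat $Y^*\cV Y-\cV$ and the mixed terms of $[\cV,R]$. Write $6\cV=\mathbf a^*\mathbf a$ with $\mathbf a=V^{1/2}a_xa_ya_z$, so that $\|\mathbf a\xi\|\lesssim|\Lambda\xi|_t$. Both operators are combinations of $\mathbf a^*\mathbf d$, $\mathbf d^*\mathbf a$ and $\mathbf d^*\mathbf d$. Up to permutations of $x,y,z$, the map $\mathbf d$ is $V^{1/2}$ times a combination of
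\[
Z_xa_ya_z,\quad\Op(r(x,\cdot,\cdot))a_ya_z;\qquad Z_xZ_y(a_z+Z_z),\quad\sfq(x,y)Z_z;\qquad\sfq(x,y)a_z,\quad\Op(r(x,y,\cdot))a_z .
\]
We claim that $\|\mathbf d\xi\|\lesssim\min(\eps^3,\rho)|\Lambda^2\xi|_t$. For the first two terms this follows from \eqref{eq:z1}. The next two are bounded by $\min(\eps^3,\rho)\,\rho\|\Lambda^2\xi\|$. The last two are bounded by $\eps^3\rho\|\Lambda\xi\|$ thanks to \eqref{eq:z2}, and by $\rho|\Lambda\xi|_t$ thanks to the choice of $U_t$. The claim implies both inequalities in \eqref{eq:neg} for the three products.
\end{proof}

\subsection{From commutator series to unitary operators}

For $G=K,K',R$ put $\hat G=\1(\cN\le M)G\1(\cN\le M)$. Define the unitary operator
\[
T(t)=e^{\hat K}e^{\hat K'}Ye^{\hat R}.
\]

\begin{lemma}\label{lem:T}
The orders $J$ of the three series and an integer $n_0$ can be chosen so that the following holds for all small $\kappa$. For $k\ge0$,
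\begin{equation}\label{eq:T1}
\|\Lambda^kT\xi\|+\|\Lambda^kT(0)^*\xi\|\lesssim\|\Lambda^k\xi\| .
\end{equation}
If $\zeta(t)\in\cF^{\le2N^\kappa}$, then
\begin{equation}\label{eq:T2}
\|(\cG_0T-T\cG_4)\zeta\|\lesssim N^{-2}\rho\,|\zeta|_t .
\end{equation}
If $\xi\in\cF^{\le n}$ with $n\le N^\kappa$, then
\begin{equation}\label{eq:T3}
\|\1(\cN>n+n_0)T(0)^*\xi\|\lesssim N^{-1}\|\xi\| .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Moments.} Let $f=k_3$ or $f=r$. On $\cF^{\le M}$ we have $[\Op(f)^*,\Op(f)]\lesssim\|f\|^2+M^2\|f\|_\times^2\lesssim1$. By induction on the particle number, $\|\Op(f)\xi\|\lesssim\|\Lambda^{1/2}\xi\|$ there. The other parts of $\hat K$, and $\hat K'$, have norm at most $\eps^{1/4}$. Hence $|\langle\xi,[\Lambda^{2k},\hat G]\xi\rangle|\lesssim\|\Lambda^k\xi\|^2$, and Gr\"onwall's lemma gives $\|\Lambda^ke^{s\hat G}\xi\|\lesssim\|\Lambda^k\xi\|$ for $|s|\le1$. This proves \eqref{eq:T1}.

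Moving annihilation operators through $\hat R$ lowers the cutoff $M$ and produces the commutators estimated before \eqref{eq:tame}. So Duhamel's formula also gives
\begin{equation}\label{eq:tameR}
|\Lambda^ke^{s\hat R}\xi|_t\lesssim|\Lambda^{k+2}\xi|_t .
\end{equation}

\emph{Proof of \eqref{eq:T2}.} With $O_s=\sum_{j\le J}s^j\ad_G^jO/j!$, differentiation in $s$ shows that
\begin{equation}\label{eq:taylor}
Oe^{\hat G}-e^{\hat G}O^G=\int_0^1e^{s\hat G}\Big([O_s,\hat G-G]+\frac{s^J}{J!}\ad_G^{J+1}O\Big)e^{(1-s)\hat G}ds .
\end{equation}
We use this for $(O,G)=(\cG_0,K),(\cG_1,K'),(\cG_3,R)$. The bracket then acts on vectors $\xi$ with $\|\Lambda^k\xi\|\lesssim N^{\kappa k}\|\zeta\|$ for all $k$. In the third case, \eqref{eq:tameR} also gives $|\Lambda^k\xi|_t\lesssim N^{\kappa(k+2)}|\zeta|_t$.

The first term vanishes on $\cF^{\le M/2}$. Since $\cD$ commutes with the cutoff, its norm on $\xi$ is $\lesssim g^2\|\Lambda^C\xi\|$ in the first two cases. In the third it is $\lesssim N^C\rho|\Lambda^C\xi|_t$, by \eqref{eq:neg} and \eqref{eq:tame}. As $M=N^{2\kappa}$ and $k$ is arbitrary, this term is bounded by $\rho|\zeta|_t$ times any negative power of $N$.

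For the second term, note that the kernels $e$ of $\ad_GO$ satisfy $\|e\|\lesssim g^2$ in the first two cases and $\|e\psi\|\lesssim N^C\rho|\psi|_t$ in the third. We claim that $J$ further commutators improve these bounds by a factor $\eps^{J/10-C}$, with $C$ independent of $J$. For $K'$ this is clear from $\|k_{31}\|\lesssim\eps^2$.

For $K$ and $R$, consider a connected graph with the vertex $e$ and $J$ pure vertices. Each of these has at most five legs, norm $\lesssim1$ and $\|\cdot\|_\times\lesssim\eps$. At most $C$ vertices lie within distance two of $e$. A maximal matching among the vertices not adjacent to $e$ therefore contains at least $J/10-C$ pairs of neighbours. By connectedness each pair keeps a leg, so by (C1) its contraction has $L^2$ norm $\lesssim\eps$.

The graph acts on $\psi$ in two steps. First, $e$ is applied to the tensor product of $\psi$ with the creating vertices attached to $e$. The result is then contracted with the $L^2$ kernel formed by all other vertices, whose norm is $\lesssim\eps^{J/10-C}$. Together with $|r\otimes\psi|_t\lesssim|\psi|_t$, this proves the claim. We obtain \eqref{eq:T2} by choosing the three orders large, one after the other, and then $\kappa$ small.

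\emph{Proof of \eqref{eq:T3}.} At $t=0$ we have $Y=1$, and $\hat K+\hat R$ has norm $\lesssim\eps^{1/4}$. With a time-ordered exponential in $s$,
\[
T(0)^*=\exp\big(-e^{-\hat R}\hat K'e^{\hat R}\big)\,\mathcal T\exp\Big(-\int_0^1e^{-s\hat R}(\hat K+\hat R)e^{s\hat R}ds\Big).
\]
Truncating both series at order $16$ costs $O(N^{-1})$. We apply \eqref{eq:taylor} to $O=K'$ and $O=K+R$, and estimate it as above with $\|\cdot\|$ in place of $|\cdot|_t$. This shows that on $\cF^{\le2N^\kappa}$ each factor is within $O(N^{-2})$ of a Wick polynomial of fixed degree. The claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

After multiplying $T$ by a time-dependent phase, we have $\cG_4=\cD+\dG(A)+\cE$ with $\cE$ negligible. Put $\zeta_0=\1(\cN\le n+n_0)T(0)^*\xi$, and solve
\[
(\cD+\dG(A))\zeta^{(0)}=0,\quad\zeta^{(0)}(0)=\zeta_0;\qquad(\cD+\dG(A))\zeta^{(j+1)}=-\cE\zeta^{(j)},\quad\zeta^{(j+1)}(0)=0 .
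\]
Let $c,k$ be as in \eqref{eq:neg}. Fix $J$ with $\eps^{cJ/2}\le N^{-k-2}$ and put $n_1=n_0+J\deg\cE$. Then $\zeta^{(j)}\in\cF^{\le n+n_1}$ for $j\le J$.

Let $Z_j=\sup_t\|\zeta^{(j)}\|+\big\||\zeta^{(j)}|_t\big\|_{L^2_t}$. By Lemma~\ref{lem:lin}, \eqref{eq:neg} and the hypothesis $n+\mathsf C_{n+n_1}\le N^\kappa$,
\[
Z_0\lesssim N^{C\kappa}\|\xi\|,\qquad Z_{j+1}\lesssim N^{C\kappa}\eps^c(\log N)Z_j .
\]
For small $\kappa$ this gives $Z_j\le\eps^{cj/2}\|\xi\|$ for $1\le j\le J$. The sum $\zeta=\sum_{j\le J}\zeta^{(j)}$ satisfies $\cG_4\zeta=\cE\zeta^{(J)}$. By the second bound in \eqref{eq:neg} and by \eqref{eq:T2},
\[
\int_0^\infty\|\cG_0T\zeta\|\,dt\lesssim N^{-1}\|\xi\| .
\]
Duhamel's formula and \eqref{eq:T3} now give $\|e^{-\ui t\mathbb H}W_0\xi-W_tT\zeta\|\lesssim N^{-1}\|\xi\|$ for all $t\ge0$.

The evolution of $\zeta^{(0)}$ conserves $\cN$. Hence, by \eqref{eq:T1},
\[
\|\Lambda^{3/4}T\zeta\|\lesssim\|\Lambda^{3/4}\zeta_0\|+N^\kappa\eps^{c/2}\|\xi\|\lesssim\|\Lambda^{3/4}\xi\| .
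\]
Finally, \eqref{eq:T1} with a large exponent shows that $\Xi_t=\1(\cN\le M)T\zeta$ differs from $T\zeta$ by $O(N^{-1})\|\xi\|$. \qed

\section{Estimates on the dynamics of finitely many particles}\label{sec:4}

\subsection{Free estimates and proof of Lemma~\ref{lem:lin}}\label{sec:lin}

We use the endpoint Strichartz estimate in $\R^3$ \cite{KT} and the local smoothing estimate \cite{KPV}, which holds in every dimension:
\begin{equation}\label{eq:free}
\|e^{\ui t\Delta}u\|_{L^2_tL^6_x}\lesssim\|u\|,\qquad\int\big\|\1(|x-y|\le\ell)|\nabla|^{1/2}e^{\ui t\Delta}u\big\|^2dt\lesssim\ell\|u\|^2 .
\end{equation}
For a set $S$ of particles, let $H_S^0$ be $H^{(n)}$ without the $V_\alpha$ for which $\alpha$ meets $S$. If $i\ne j$ lie in $S$ and $i\in\alpha$, then
\begin{equation}\label{eq:IO}
\|w_{ij}e^{-\ui tH_S^0}V_\alpha^{1/2}\|\lesssim\jb t^{-3/2}.
\end{equation}
This is the argument of Iorio and O'Carroll \cite{IO}. The dynamics of the other particles and of $x_i+x_j$ commute with $w_{ij}$ and can be dropped. When these variables are fixed, $V_\alpha$ confines $x_i-x_j$ to a ball of bounded radius. Since $w\in L^2\cap L^\infty$, the bound follows from the explicit kernel of $e^{\ui t\Delta}$. The same proof applies with $U_s(x_i)$ in place of $w_{ij}$.

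\begin{proof}[Proof of Lemma~\ref{lem:lin}]
We use the Rademacher--Menshov argument in the following form. Let $\cU(t)$ be unitary and let $\mathfrak n_t$ be seminorms with $\|\mathfrak n_t(\cU(t)v)\|_{L^2_t}\le a\|v\|$ for all $v$. Suppose that $v(0)=0$ and $\|v(t')-v(t)\|^2\le\int_t^{t'}f_0^2$. Divide $[0,\infty)$ into $P\ge2$ intervals, and let $\tilde v$ take on each of them the value of $v$ at the left endpoint. Then
\begin{equation}\label{eq:RM}
\|\mathfrak n_t(\cU(t)\tilde v(t))\|_{L^2_t}\lesssim a\|f_0\|_2\log P .
\end{equation}
Indeed, by the binary expansion of the index of the interval, $\tilde v$ is a sum of $O(\log P)$ step functions. The nonzero values of each are increments of $v$ over disjoint intervals, so each contributes at most $a\|f_0\|_2$.

First let $A=F_1=F_2=0$. Duhamel's formula relative to $H^0_{\{i,j\}}$, with \eqref{eq:free}, \eqref{eq:IO} and Young's inequality, bounds $w_{ij}u$ and $U_t(x_i)u$ in $L^2_tL^2$ by $Cn\mathsf C_n\|u(0)\|$.

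For $B_t$, write $u=e^{-\ui t\cK}(u(0)+v)$. By duality from \eqref{eq:free}, we may take $f_0=Cn^C\|\cV^{1/2}u\|$. By \eqref{eq:g} there is a division into $P\lesssim N$ intervals with $\int_Ig^2\le1$ on each. Then $v-\tilde v$ contributes $\lesssim\|f_0\|_2$, because $\|B_t\|\lesssim g$. So does $\tilde v$, by \eqref{eq:RM} with $a\lesssim\eps^{1/3}$. The term with $\rho$ is immediate.

Duhamel's formula extends the result to nonzero $A$ and $F_1$. For $F_2$, let $\cU$ be the propagator of $H^{(n)}+\dG(A)$, let $\mathfrak n_t=|\cdot|_t$ and let $v=\int_0^t\cU^*F_2$. We may take $a\lesssim(n\mathsf C_n)^C$ and, by duality, $f_0=af$. Choose $P=N^{2J}$ intervals that carry equal parts of $\|F_2\|_{L^1_tL^2}$. Then $v-\tilde v$ contributes at most $aP^{-1/2}\|F_2\|_{L^1_tL^2}$, and \eqref{eq:RM} bounds the rest.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:kato} for general potentials}

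By Kato's theorem \cite{Kato} and complex conjugation, the smoothing constant of $H^{(n)}$ is at most a universal multiple of
\begin{equation}\label{eq:crit}
\sup_{\operatorname{Im}z>0}(\operatorname{Im}z)^{1/2}\|\cV^{1/2}(H^{(n)}-z)^{-1}\| .
\end{equation}
In this subsection constants may depend on $n$. Let $S$ be a set of at least three particles, with relative coordinates $X$. Put $V_S=\sum_{\alpha\subset S}V_\alpha$, $\1_\ell=\1(|X|\le\ell)$ and
\[
G_\zeta=(-\Delta_X-\zeta)^{-1},\qquad G_\zeta^\tau=\ui\int_0^\tau e^{\ui t(\zeta+\Delta_X)}dt .
\]
We need the following facts.
\begin{enumerate}
\item[(F1)] The operators $\1_\ell G_\zeta^\tau$ and $\1_\ell G_\zeta V_S^{1/2}$ are compact, are norm continuous up to $\operatorname{Im}\zeta=0$, and tend to zero as $|\zeta|\to\infty$. Indeed, momenta above $p$ contribute $O((\ell\tau/p)^{1/2})$ to the first by \eqref{eq:free}, and the claim is clear for the remaining part. The second is within $O_\ell(\tau^{-1/2})$ of $\1_\ell G_\zeta^\tau V_S^{1/2}$ by \eqref{eq:IO}.
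\item[(F2)] The operator $V_S^{1/2}G_\zeta V_S^{1/2}$ is bounded uniformly in $\zeta$. This follows from the uniform bound of \cite{IO} on $f(x_i-x_j)G_\zeta f(x_k-x_l)$, valid for bounded, compactly supported $f$ and any two pairs.
\item[(F3)] $\|\1_\ell G_\zeta V_S^{1/2}\|\lesssim\ell^{1/2}$ for $\ell\ge1$. To see this for $V_\alpha$, pick $i,j\in\alpha$ and take the Fourier transform in the variables orthogonal to $x_i-x_j$. The remaining three-dimensional resolvent kernel is bounded by $C/|x-x'|$.
\item[(F4)] If $\zeta>0$, $u\in H^1_{\rm loc}$, $(-\Delta_X+V_S-\zeta)u=0$ and $\ell^{-1}\|\1_\ell u\|^2\to0$ as $\ell\to\infty$, then $u=0$. This is the many-body Rellich theorem of Adachi, Itakura, Ito and Skibsted \cite[Corollary 1.6(2)]{AIIS}. Its hypotheses, including unique continuation, hold for bounded, compactly supported interactions.
\end{enumerate}

\begin{lemma}\label{lem:cluster}
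For all $\ell,\delta>0$ there is $\ell'$ such that, for all $u\in L^2$ and $\operatorname{Im}\zeta>0$,
\[
\|\1_\ell u\|\le\delta\|V_S^{1/2}u\|+\ell'\|\1_{\ell'}(u+G_\zeta V_Su)\| .
\]
\end{lemma}

\begin{proof}
We adapt the one-body argument of Agmon and H\"ormander \cite{AH}. If the claim fails, there are $u_k$ and $\zeta_k$ such that $\|\1_\ell u_k\|=1$, $V_S^{1/2}u_k$ is bounded, and $u_k+G_{\zeta_k}V_Su_k\to0$ in $L^2_{\rm loc}$. By (F1), the sequence $\zeta_k$ is bounded. Along a subsequence, $\zeta_k\to\zeta$, $V_S^{1/2}u_k\rightharpoonup F$, and $u_k\to u=-G_{\zeta+\ui0}V_S^{1/2}F$ in $L^2_{\rm loc}$. Thus $u\ne0$ and $F=V_S^{1/2}u\ne0$.

Let $u^y=-G_{\zeta+\ui y}V_S^{1/2}F$. By (F1) and (F2), $V_S^{1/2}u^y\rightharpoonup F$ as $y\downarrow0$. Hence
\[
\|\nabla u^y\|^2-(\zeta+\ui y)\|u^y\|^2=-\langle V_S^{1/2}u^y,F\rangle\to-\|F\|^2<0 .
\]
It follows that $\zeta$ is real and positive and that $y\|u^y\|^2\to0$.

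For compactly supported $F$, the limits of $y\|u^y\|^2$ as $y\downarrow0$ and of $\ell^{-1}\|\1_\ell u\|^2$ as $\ell\to\infty$ are proportional. Both are positive multiples of the squared $L^2$ norm of the Fourier transform of $V_S^{1/2}F$ on the sphere $|p|^2=\zeta$; see \cite{AH}. By (F2) and (F3), both quantities are bounded by $C\|F\|^2$, uniformly in $y$ and $\ell\geq1$. By density, $\ell^{-1}\|\1_\ell u\|^2\to0$ for our $F$. This contradicts (F4).
\end{proof}

Suppose that \eqref{eq:crit} is infinite. Then there are $u_k=(H^{(n)}-z_k)^{-1}f_k$ with $\|\cV^{1/2}u_k\|=1$ and $\|f_k\|^2/\operatorname{Im}z_k\to0$. We show by downward induction on $|S|$ that $\1_\ell u_k\to0$ for all $S$ and $\ell$. For $|S|=3$ this contradicts the normalisation.

Write $H_S^0=-\Delta_X+H'$, where $H'$ acts on the other variables. By the spectral theorem, Lemma~\ref{lem:cluster} holds with $\zeta=z_k-H'$. Since $\delta$ is arbitrary, it suffices to show that $\1_{\ell'}v_k\to0$ for every $\ell'$, where
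\[
v_k=u_k+(H_S^0-z_k)^{-1}V_Su_k=(H_S^0-z_k)^{-1}\Big(f_k-\sum\nolimits'V_\alpha u_k\Big).
\]
The sum runs over the triples that meet both $S$ and its complement. It is empty if $|S|=n$.

The term with $f_k$ tends to zero by \eqref{eq:free}. In the others, \eqref{eq:IO} lets us replace the resolvent by $G^\tau_{z_k-H'}$, with an error $O(\tau^{-1/2})$. By (F1), $\sup_\zeta\|\1_{\ell'}G_\zeta^\tau(1-\1_{\ell''})\|\to0$ as $\ell''\to\infty$. Finally, $\1_{\ell''}V_\alpha u_k\to0$ by the induction hypothesis for $S\cup\alpha$. Letting $k$, $\ell''$ and $\tau$ tend to infinity, in this order, completes the induction. \qed

\subsection{Proof of Proposition~\ref{prop:kato} for monotone potentials}

We use Lavine's positive commutator \cite{Lavine}, with a cutoff in the relative momenta that makes the estimate uniform in the energy. Constants are now independent of $n$. Let $u=(H^{(n)}-z)^{-1}f$ with $\|f\|^2=\operatorname{Im}z$, and put $\Gamma=1+\|\cV^{1/2}u\|$. By \eqref{eq:crit} we must show that $\Gamma\lesssim n^C$.

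Write $x_{ij}=x_i-x_j$ and $p_{ij}=-\ui(\nabla_i-\nabla_j)/2$. Let $0<\hbar<1$, and let $m$ be smooth, bounded with all its derivatives, with $m(0)=0$. Then
\begin{equation}\label{eq:high}
\|w_{ij}u\|\lesssim n\Gamma,\qquad\|w_{ij}m(\hbar p_{ij})u\|\lesssim\hbar^{1/4}n\Gamma .
\end{equation}
To prove this, use the resolvent identity relative to $H^0_{\{i,j\}}$ and write the resolvent as a time integral. The first bound follows from \eqref{eq:free} and \eqref{eq:IO}. In the second, local smoothing bounds the term with $f$ by $C\hbar^{1/2}$, and the times $t\le\tau$ by $C(\hbar\tau)^{1/2}n\Gamma$. Later times contribute $\lesssim\tau^{-1/2}n\Gamma$ by \eqref{eq:IO}, because $w\,m(\hbar p)w^{-1}$ is uniformly bounded. We take $\tau=\hbar^{-1/2}$.

With $F(x)=x/\jb x$, define
\[
\cM_{ij}=\chi(\hbar p_{ij})\big(F(x_{ij})\cdot p_{ij}+p_{ij}\cdot F(x_{ij})\big)\chi(\hbar p_{ij}),\qquad\cM=\sum_{i<j}\cM_{ij}.
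\]
The equation for $u$ gives $|\langle u,[H^{(n)},\cM]u\rangle|\lesssim\|\cM\|\lesssim n^2/\hbar$. The function $\jb x$ is convex and $-\Delta^2\jb x=15\jb x^{-7}$. Hence $\ui[\cK,\cM_{ij}]\gtrsim\chi(\hbar p_{ij})\jb{x_{ij}}^{-7}\chi(\hbar p_{ij})$. Using $\cV\lesssim n\sum\jb{x_{ij}}^{-7}$ and \eqref{eq:high}, we get
\begin{equation}\label{eq:kin}
\langle u,\ui[\cK,\cM]u\rangle\ge cn^{-1}\|\cV^{1/2}u\|^2-Cn^4\hbar^{1/2}\Gamma^2 .
\end{equation}

Fix a triple, say $\alpha=\{1,2,3\}$, and $j\notin\alpha$. Then $P=\ui[V_\alpha,\sum_{i\in\alpha}\cM_{ij}]$ is an $\hbar$-pseudodifferential operator in four particles, with symbol in the class $S(w_{12}^2)$; see \cite[Chapter 4]{Zw}. Its principal symbol is
\[
P_0=-\sum_{i\in\alpha}\nabla_iV_\alpha\cdot\mathsf G(\xi_{ij})F(x_{ij}),
\]
where $\xi_{ij}=(\xi_i-\xi_j)/2$ and $\mathsf G$ is the Jacobian matrix of $\xi\chi(\xi)^2$. We split
\[
\mathsf G(\xi_{ij})=1+(\mathsf G(\xi_{1j})-1)+(\mathsf G(\xi_{ij})-\mathsf G(\xi_{1j})).
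\]
The first part contributes
\[
-2\sum_{\{i,l\}\subset\alpha}\frac{\partial V_\alpha}{\partial|x_{il}|^2}\,x_{il}\cdot\big(F(x_{ij})-F(x_{lj})\big)\ge0,
\]
because $V$ is monotone and $F$ is the gradient of a convex function. Let $m(\xi)=\xi/\jb\xi$. Since $\sum_i\nabla_iV_\alpha=0$, the second part contributes $O(\jb{x_{1j}}^{-1}|m(\xi_{1j})|)$. The third contributes $O(|m(\xi_{12})|+|m(\xi_{13})|)$. Both vanish outside the support of $V_\alpha$. For $0<\delta<1$ we conclude that
\[
w_{12}^{-2}P_0+C\delta+C\delta^{-3}\sum_{l\in\{2,3,j\}}w_{1l}^2|m(\xi_{1l})|^2\ge0 .
\]
This symbol and its derivatives are $O(\delta^{-3})$. By the sharp G\aa rding inequality \cite[Theorem 4.32]{Zw}, its quantisation is bounded below by $-C\hbar\delta^{-3}$. We test with $w_{12}u$, apply \eqref{eq:high} and take $\delta=\hbar^{1/8}$. The result is
\[
\langle u,Pu\rangle\ge-C(\delta+\delta^{-3}\hbar^{1/2})n^2\Gamma^2\ge-C\hbar^{1/8}n^2\Gamma^2 .
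\]
The same bound holds for $\ui[V_\alpha,\sum_{\{i,j\}\subset\alpha}\cM_{ij}]$. Its principal symbol is the sum of $P_0$ over $j\in\alpha$, and it is nonnegative up to $O(|m(\xi_{12})|+|m(\xi_{13})|)$.

Summing these $O(n^4)$ terms and using \eqref{eq:kin}, we obtain
\[
n^{-1}\|\cV^{1/2}u\|^2\lesssim n^2/\hbar+n^6\hbar^{1/8}\Gamma^2 .
\]
If $\hbar$ is a small multiple of $n^{-56}$, this gives $\Gamma\lesssim n^{30}$. \qed

\appendix
\section{Properties of the Gross--Pitaevskii equation}\label{app}

Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved that finite energy solutions of \eqref{eq:GP} are global and belong to $L^{10}(\R\times\R^3)$. By their persistence of regularity lemma, $\varphi_0\in H^6$ implies
\[
\varphi\in L^q(\R;W^{6,r}(\R^3))\qquad\text{whenever}\quad\frac2q+\frac3r=\frac32,\quad2\le q\le\infty .
\]
We use three consequences of this and of the Sobolev inequality.

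The case $q=2$, together with $q=\infty$, gives \eqref{eq:g}.

By the case $q=\infty$, the function $\gamma_0(x)=\sup_{|y-x|\le1}\max_{|a|\le4}|\partial^a\varphi_{\eps^4t}(y)|$ satisfies $\|\gamma_0\|_2\lesssim1$ and $\|\gamma_0\|_\infty\lesssim g$. It also bounds $\partial_t\varphi$ and its first two spatial derivatives, by \eqref{eq:GP}. Thus a product of $d\ge3$ factors $\phi$, at points within distance $\eps^{-2}$ of $\bar x$, is bounded by $C\eps^d\gamma_0(\eps^2\bar x)^3$. Each spatial derivative gains $\eps^2$, and a time derivative gains $\eps^4$. In \eqref{eq:point} we take $\gamma=C\gamma_0^3$.

By the case $q=4$, both $\varphi$ and $\partial_t\varphi$ belong to $L^4(\R;W^{1,4})$. Summing over the unit cubes $Q$ of $\R\times\R^3$, we get
\begin{equation}\label{eq:cubes}
\sum_Q\sup_Q|\varphi|^4<\infty .
\end{equation}

\end{document}
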